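\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\Fq{{\mathbb F}_q}
\def\mm{{\mathsf m}}
\def\he{\mathscr{H}}
\def\Sym{\mathfrak{S}}
\def\XX{\mathfrak{X}}
\def\cP{\mathcal{P}}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\Hilb{\mathrm{Hilb}_n}
\def\ve{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}

\title[Hessenberg varieties and Hilbert schemes]{Quantum cohomology of Hessenberg varieties and the Hilbert scheme of points}
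\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We identify the localized equivariant small quantum cohomology of an arbitrary regular semisimple Hessenberg variety of type A with the restriction of the Procesi bundle to a formal Darboux chart of the Hilbert scheme of points in the plane. Up to a mirror map, the chart is given by explicit determinants. As a consequence, the small quantum cohomology is semisimple, and the joint eigenspaces of the tautological divisors are Young permutation modules for the dot action. The elementary coefficients of the chromatic symmetric function count intersection points with the Lagrangians of Grojnowski and Nakajima.
\end{abstract}
\maketitle

\section{Hessenberg varieties and Hilbert schemes}
Fix $n\geq 2$ and write $[n]=\{1,\ldots,n\}$. Let $\mm:[n]\to[n]$ be a \emph{Hessenberg function}, so that $\mm$ is weakly increasing and $\mm(a)\geq a$ for all $a$. For an operator $T$ on an $n$-dimensional vector space, the \emph{Hessenberg variety} is
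\[
\he(\mm,T):=\{\text{complete flags }V_\bullet : TV_a\subseteq V_{\mm(a)}\text{ for all }a\}.
\]
The indifference graph $G(\mm)$ on $[n]$ has edges $E=\{\{a,b\}:a<b\leq\mm(a)\}$. We expand its chromatic quasisymmetric function \cite{SW} in the elementary basis as
\[
X_{G(\mm)}(x;q)=\sum_{\lambda\vdash n}c_\lambda(q)e_\lambda .
\]

These coefficients govern the geometry of Hessenberg varieties. Abreu, Nigro and Ram \cite{ANR} showed that, for every operator $T$ over $\Fq$, the number of points of $\he(\mm,T)$ is $\sum_\lambda c_\lambda(q)\,\mathrm{fl}_\lambda(T)$, where $\mathrm{fl}_\lambda(T)$ counts the $T$-invariant flags of type $\lambda$. Over $\CC$, take a diagonal matrix $S$ with distinct eigenvalues and put
\[
Y:=\he(\mm,S).
\]
This is a smooth projective variety of dimension $|E|$ \cite{DPS}. Its cohomology carries Tymoczko's dot action of the symmetric group $\Sym_n$ \cite{Tym}, whose graded Frobenius characteristic is $\sum_\lambda c_\lambda(q)h_\lambda$ by a theorem of Brosnan and Chow \cite{BC} and Guay-Paquet \cite{GP}.

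The Stanley--Stembridge conjecture $c_\lambda(1)\geq0$ was proved by Hikita \cite{Hik}, and again by Griffin, Mellit, Romero, Weigl and Wen \cite{GMRWW} using Macdonald polynomials. The refinement $c_\lambda(q)\in\mathbb N[q]$ is the main result of the preprint \cite{OAI}. Thus $H^*(Y)$ is abstractly a sum of Young permutation modules, and one would like the geometry of $Y$ to produce such a decomposition. Harada, Precup and Tymoczko \cite{HPT} built permutation bases of certain subrepresentations. Cho, Hong and Lee \cite{CHL} decomposed the cohomology of the permutohedral variety, and Cho and Park \cite{CP} treated lollipop graphs.

We approach this question by determining the small quantum cohomology of $Y$. For the full flag variety, this ring is described by the Toda lattice (Givental and Kim \cite{GK}, Kostant \cite{Kos}). The permutohedral variety is covered by toric mirror symmetry (see \cite{Iri}). Benedetti and Perrin \cite{BP} studied the closely related hyperplane sections of adjoint varieties, and the monodromy action on their quantum cohomology is used in \cite{BBP}. In general $Y$ is not homogeneous, toric or Fano. We show that a single space, the isospectral Hilbert scheme of Haiman \cite{Hai}, describes the answer for every $\mm$.

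To state the result we need notation on both sides. The diagonal torus $\TT$ acts on $Y$, with equivariant parameters $t_1,\ldots,t_n$. Put $u_a=c_1^\TT(V_a/V_{a-1})$. Let
\[
R:=H^*_\TT(Y)[[Q_1,\ldots,Q_{n-1}]]
\]
be the equivariant small quantum cohomology ring, with complex coefficients, where $Q_a$ records the degree of $\det V_a^*$ on a curve. We write $O(Q)$ for a power series in the $Q_a$ with zero constant term. Adjoin a variable $\kappa_1$, set $\kappa_a=\kappa_1Q_1\cdots Q_{a-1}$, and define
\[
\Lambda:=\CC[[Q]][Q^{-1},\kappa_1^{\pm1}],\qquad A:=R[Q^{-1},\kappa_1^{\pm1}],\qquad B:=A^{\Sym_n}.
\]
We will see that the dot action respects the quantum product and that $R^{\Sym_n}=\CC[u][[Q]]$. So the $u_a$ and $\kappa_a$ are coordinates on $\Spec B$.

Let $\Hilb$ be the Hilbert scheme of $n$ points in the plane with coordinates $(t,y)$. The \emph{isospectral Hilbert scheme} $\XX_n$ is the reduced fiber product of $\Hilb$ and $(\CC^2)^n$ over the symmetric power of the plane. The direct image of its structure sheaf on $\Hilb$ is the \emph{Procesi bundle} $\cP$.

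Call $j:[n]\to\ZZ_{\geq0}$ a \emph{level function} for $\mm$ if, for all $a<b$,
\[
j(a)-j(b)\in\{0,1\}\ \text{ when }\{a,b\}\in E,\qquad j(a)-j(b)\geq1\ \text{ when }\{a,b\}\notin E.
\]
Let $r_j(a)$ be the number of $b<a$ with $j(b)=j(a)$, and set
\[
\tau_j:=\det\big(t_i^{\,r_j(a)}y_i^{\,j(a)}\big)_{i,a\in[n]},\qquad \dot\tau_j:=\sum_{i=1}^n t_iy_i\frac{\partial\tau_j}{\partial y_i}.
\]
Let $U_j\subseteq\Hilb$ be the open set of subschemes $\xi$ for which the monomials $t^{r_j(a)}y^{j(a)}$ form a basis of $\cO_\xi$. The ratios $\dot\tau_j/\tau_j$ and $\tau_{j'}/\tau_j$ are regular functions on $U_j$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every Hessenberg function $\mm$, there is a morphism $\Phi:\Spec B\to\Hilb$ with the following properties.
\begin{enumerate}
\item There is an $\Sym_n$-equivariant isomorphism of $B$-algebras
\[
\Phi^*\cP\simeq A
\]
which takes the coordinates $t_i$ to the equivariant parameters and the coordinates $y_i$ to the Seidel elements of Proposition \ref{prop:seidel}.
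\item The image of $\Phi$ lies in $U_j$ for every level function $j$. For each $a\in[n]$ there are level functions $j,j'$ such that $j'-j$ is the indicator function of $a$, and for any such pair
\[
\Phi^*\Big(\frac{\tau_{j'}}{\tau_j}\Big)=\kappa_a\big(1+O(Q)\big),\qquad
\Phi^*\Big(\frac{\dot\tau_{j'}}{\tau_{j'}}-\frac{\dot\tau_j}{\tau_j}\Big)=u_a+O(Q).
\]
\item The form $\sum_i dt_i\wedge d\log y_i$ pulls back to $\sum_a du_a\wedge d\log\kappa_a$.
\end{enumerate}
\end{theorem}

The error terms in (2) constitute a mirror map. Apart from this change of variables, $\Phi$ and hence $A$ can be computed from the determinants $\tau_j$ alone (Remark \ref{rem:unique}). For the full flag variety the $\tau_j$ are, up to elementary factors, the Hankel determinants that solve the open Toda lattice.

Now let $K$ be an algebraic closure of the fraction field of $\Lambda$, and let $QH(Y)=H^*(Y)\otimes K$ carry the nonequivariant small quantum product. For $\lambda\vdash n$, let $L^\lambda\subseteq\Hilb$ be the closure of the set of subschemes supported at distinct points of the line $t=0$ with multiplicities $\lambda_1,\lambda_2,\ldots$. These are the Lagrangians by which Grojnowski \cite{Gro} and Nakajima \cite{Nak} realized the monomial symmetric functions.

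\begin{theorem}\label{thm:ss}
For every Hessenberg function $\mm$, the following hold.
\begin{enumerate}
\item The algebra $QH(Y)$ is semisimple.
\item The dot action permutes its $n!$ primitive idempotents, and all stabilizers are Young subgroups. The spans of the orbits are exactly the joint eigenspaces of quantum multiplication by $u_1,\ldots,u_n$.
\item The orbits of type $\lambda$ are in bijection with the $\Lambda$-algebra homomorphisms $\beta:B\to K$ such that $\Phi(\beta)\in L^\lambda$. Their number is $c_\lambda(1)$.
\end{enumerate}
\end{theorem}

Small quantum cohomology can fail to be semisimple even for homogeneous spaces \cite{ChP}, so (1) is not a formal consequence of the torus action. Part (2) gives a permutation basis and a permutation module decomposition over $K$ that involve no choices. It also gives a meaning to the point counts of \cite{ANR} at $q=1$.

\begin{corollary}\label{cor:count}
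Let $T$ be regular semisimple over $\Fq$, and let $\mu$ list the degrees of the irreducible factors of its characteristic polynomial. Then $|\he(\mm,T)|$ is given by a polynomial in $q$, depending only on $\mm$ and $\mu$, whose value at $1$ is the number of primitive idempotents of $QH(Y)$ fixed by a permutation of cycle type $\mu$.
\end{corollary}

The proofs do not use \cite{Hik,GMRWW,OAI}, so they include a geometric proof of Hikita's theorem. They do not recover its graded refinement. The idea that Seidel elements place equivariant quantum cohomology over a Lagrangian in the cotangent bundle of the dual torus is due to Teleman \cite{Tel}. The new point here is that, for Hessenberg varieties, this Lagrangian lifts to the Hilbert scheme. This rests on the cancellation in Lemma \ref{lem:leading}.

In Section \ref{sec:seidel} we describe the invariants of the dot action on $R$ and introduce the Seidel elements, with examples. Section \ref{sec:main} contains the proofs of the results above. In the Appendix we derive the eigenvalues of the Seidel elements from the theory of shift operators.

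\section{The dot action and Seidel elements}\label{sec:seidel}
We recall some standard facts \cite{DPS,Tym}. The $\TT$-fixed points of $Y$ are the coordinate flags, indexed by $w\in\Sym_n$, and $u_a|_w=t_{w(a)}$. The tangent weights at $w$ are $t_{w(b)}-t_{w(a)}$, for the edges $a<b$. The ring $H:=H_\TT^*(Y)$ is free of rank $n!$ over $\CC[t]$, and a class is determined by its restrictions to the fixed points. These satisfy
\begin{equation}\label{eq:gkm}
f|_w\equiv f|_{w\cdot(a\,b)}\pmod{t_{w(b)}-t_{w(a)}}\qquad\text{for }\{a,b\}\in E.
\end{equation}
The dot action is defined by $(\sigma f)|_{\sigma w}=\sigma(f|_w)$. It permutes the $t_i$ and fixes each $u_a$.

Write $e$ for the identity permutation and $\Sym_{n-1}$ for the stabilizer of $1$. Put
\[
\delta:=\prod_{a<b,\ \{a,b\}\in E}(t_b-t_a).
\]

\begin{lemma}\label{lem:classical}
We have $H^{\Sym_n}=\CC[u_1,\ldots,u_n]$. For a subgroup $\Gamma\leq\Sym_n$, the ring $H^\Gamma$ is free over $\CC[u]$ of rank $[\Sym_n:\Gamma]$. If $(f_k)$ is a homogeneous basis, then
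\[
\Delta_\Gamma:=\det\big((\sigma f_k)|_e\big)_{\sigma\in\Sym_n/\Gamma,\ k}
\]
is nonzero. Moreover, $\delta$ divides $\Delta_{\Sym_{n-1}}$, and $\Delta_{\{e\}}$ is a constant multiple of $\delta^{n!/2}$.
\end{lemma}
\begin{proof}
An invariant class is determined by its restriction to $e$, and $u_a|_e=t_a$. This gives the first statement. The graded ring $H$ is Cohen--Macaulay and finite over $\CC[u]$, hence free, and so is its summand $H^\Gamma$. Since $\Gamma$ acts freely on the fixed points, localization shows that $H^\Gamma$ has rank $n!\,[\Sym_n:\Gamma]$ over $\CC[t]^{\Sym_n}$. Its rank over $\CC[u]$ is therefore $[\Sym_n:\Gamma]$.

The map $f\mapsto((\sigma f)|_e)_\sigma$ is injective on $H^\Gamma$, and it is linear when $u_a$ is identified with $t_a$. Hence $\Delta_\Gamma\neq0$. For an edge $\{a,b\}$, the rows indexed by $\sigma\Gamma$ and $(a\,b)\sigma\Gamma$ agree modulo $t_b-t_a$, by \eqref{eq:gkm}. There is one such pair of distinct rows when $\Gamma=\Sym_{n-1}$, and there are $n!/2$ disjoint pairs when $\Gamma=\{e\}$. So $\delta$ divides $\Delta_{\Sym_{n-1}}$ and $\delta^{n!/2}$ divides $\Delta_{\{e\}}$.

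Finally, $\CC[u]$ and $\CC[t]$ have the same Hilbert series, so a basis of $H$ over $\CC[u]$ has the same degrees as a basis of $H^*(Y)$. By Poincar\'e duality, the polynomial $\Delta_{\{e\}}$ has degree $n!\,|E|/2$, which is the degree of $\delta^{n!/2}$.
\end{proof}

\begin{lemma}\label{lem:dot}
The dot action preserves the quantum product on $R$.
\end{lemma}
\begin{proof}
As $S$ runs over the connected space of regular diagonal matrices, the varieties $\he(\mm,S)$ form a smooth projective family of $\TT$-varieties. Parallel transport preserves restrictions to fixed points, degrees of curves and equivariant Gromov--Witten invariants. A permutation matrix $\sigma$ maps $\he(\mm,S)$ isomorphically onto $\he(\mm,\sigma S\sigma^{-1})$. It preserves the bundles $V_a$, sends $w$ to $\sigma w$ and permutes the $t_i$. The dot action of $\sigma$ is this isomorphism followed by parallel transport.
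\end{proof}

From now on, products in $R$ and $A$ are quantum products. By Lemma \ref{lem:classical} and $Q$-adic completeness,
\[
B_0:=R^{\Sym_n}=\CC[u][[Q]],\qquad B=B_0[Q^{-1},\kappa_1^{\pm1}],
\]
and a basis of $H^\Gamma$ over $\CC[u]$ is also a basis of $A^\Gamma$ over $B$.

The algebra $(H\otimes_{\CC[t]}\CC(t))[[Q]]$ is free over the complete local ring $\CC(t)[[Q]]$, and modulo $Q$ it is a product of copies of $\CC(t)$ indexed by $\Sym_n$. By lifting idempotents we get, for each $w$, a unique $\CC[t][[Q]]$-algebra homomorphism
\[
\ve_w:R\to\CC(t)[[Q]]\quad\text{with}\quad\ve_w(f)=f|_w+O(Q)\ \text{ for }f\in H.
\]
These maps are jointly injective. By uniqueness, $\ve_{\sigma w}(\sigma f)=\sigma(\ve_w(f))$. We extend them $\Lambda$-linearly to $A$ and put $\ve=\ve_e$.

\begin{lemma}\label{lem:unit}
The map $\ve$ is injective on $B$. If $f\in B$ and $\ve(f)=g(t)+O(Q)$ with $g\in\CC(t)$, then $g$ is a polynomial, $f\in B_0$ and $f=g(u)+O(Q)$. In particular, $f$ is a unit if $g$ is a nonzero constant.
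\end{lemma}
\begin{proof}
Since $\ve(u_a)=t_a+O(Q)$, the restriction of $\ve$ to $B_0$ extends to an isomorphism $\CC(u)[[Q]]\to\CC(t)[[Q]]$. Now use $B\cap\CC(u)[[Q]]=B_0$.
\end{proof}

Seidel \cite{Sei} attached an element of quantum cohomology to each Hamiltonian circle action. We use the equivariant versions for the $n$ coordinate circles of $\TT$, multiplied by suitable monomials in the $\kappa_a$. Let $\theta_1,\ldots,\theta_n$ be the derivations $\kappa_a\,\partial/\partial\kappa_a$, acting termwise on series in $\kappa_1$ and $Q_c=\kappa_{c+1}/\kappa_c$. The following result is proved in the Appendix.

\begin{proposition}\label{prop:seidel}
There are elements $y_1,\ldots,y_n\in A$, the \emph{Seidel elements}, and a series $W=O(Q)$ in $\CC(t)[[Q]]$, such that $\sigma y_i=y_{\sigma(i)}$ for all $\sigma\in\Sym_n$ and
\[
\ve(y_i)=\kappa_i\,\frac{\prod_{b>i,\ \{i,b\}\in E}(t_b-t_i)}{\prod_{b<i,\ \{b,i\}\in E}(t_i-t_b)}\,\exp\Big(\frac{\partial W}{\partial t_i}\Big),\qquad \ve(u_a)=t_a+\theta_aW.
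\]
\end{proposition}

\begin{example}
If $\mm=(2,2)$, then $Y=\mathbb P^1$, with relations $u_1+u_2=t_1+t_2$ and $(t_1-u_1)(t_2-u_1)=Q_1$. The Seidel elements are $y_i=\kappa_1(u_2-t_i)$. Writing level functions as words, we have
\[
\tau_{00}=t_2-t_1,\qquad\tau_{10}=y_1-y_2=\kappa_1\tau_{00},\qquad\tau_{11}=y_1y_2(t_2-t_1)=\kappa_2\tau_{10}.
\]
\end{example}

\begin{example}
If $\mm=(2,3,3)$, then $Y$ is the toric del Pezzo surface of degree $6$. Nonequivariantly, $z_i=y_i/\kappa_1$ is the class of the divisor on which $V_1$ is the $i$th coordinate axis \cite{MT}. Batyrev's presentation \cite{Bat} says that $z_1z_2z_3=Q_1^2Q_2$ and that $z_i-Q_1Q_2/z_i$ does not depend on $i$. There are three solutions with $z_1=z_2=z_3$. The remaining solutions are the three rearrangements of $(-Q_1,-Q_1,Q_2)$. This agrees with $X_{G(\mm)}(x;1)=3e_3+e_{21}$.
\end{example}

\section{The main result}\label{sec:main}
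We start with two facts about level functions.

\begin{lemma}\label{lem:levels}
For each $a\in[n]$ there are level functions $j,j'$ such that $j'-j$ is the indicator function of $a$.
\end{lemma}
\begin{proof}
We use a unit interval representation of $G(\mm)$: real numbers $s_1<\cdots<s_n$, no two differing by an integer, such that $c<b$ are adjacent exactly when $s_b-s_c<1$. These can be chosen successively. If $c$ is least with $\mm(c)\geq b$, we need $s_b>s_{b-1}$, also $s_b>s_{c-1}+1$ if $c>1$, and $s_b<s_c+1$ if $c<b$. These conditions define a nonempty open interval, because when $c<b$ the vertex $c$ is equal or adjacent to $b-1$.

For each real $s>s_n$, the function $b\mapsto\lfloor s-s_b\rfloor$ is a level function. When $s$ crosses a value in $s_a+\ZZ$, only the value at $a$ changes, and it increases by one.
\end{proof}

We regard $\tau_j$ and $\dot\tau_j$ as elements of $A$ by substituting the equivariant parameters and the Seidel elements. Write $\kappa^j=\prod_a\kappa_a^{j(a)}$.

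\begin{lemma}\label{lem:leading}
For every level function $j$,
\[
\ve(\tau_j)=\kappa^j\big(\delta+O(Q)\big),\qquad \ve(\dot\tau_j)=\kappa^j\Big(\delta\sum_aj(a)t_a+O(Q)\Big).
\]
\end{lemma}
\begin{proof}
By Proposition \ref{prop:seidel}, $\ve(y_i)/\kappa_i$ is a unit of $\CC(t)[[Q]]$. The term of the determinant indexed by $\sigma\in\Sym_n$ is therefore a unit times
\[
\prod_i\kappa_i^{j(\sigma(i))}=\kappa^j\prod_{c=1}^{n-1}Q_c^{\,d_c},\qquad d_c=\sum_{i>c}\big(j(\sigma(i))-j(i)\big).
\]
Since $j$ is weakly decreasing, every $d_c$ is nonnegative, and all of them vanish exactly when $j\circ\sigma=j$. The terms with $j\circ\sigma=j$ add up to $\prod_ay_a^{j(a)}$ times one Vandermonde determinant for each level set of $j$. Hence the constant term of $\kappa^{-j}\ve(\tau_j)$ is
\[
\prod_{a<b,\ \{a,b\}\in E}(t_b-t_a)^{j(a)-j(b)}\prod_{a<b,\ j(a)=j(b)}(t_b-t_a).
\]
Every pair on the same level is an edge, and every other edge has $j(a)-j(b)=1$. So each edge contributes exactly one factor, and the product is $\delta$.

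In $\dot\tau_j$ the term indexed by $\sigma$ is multiplied by $\sum_ij(\sigma(i))t_i$. This gives the second formula.
\end{proof}

\begin{proposition}\label{prop:planar}
For every level function $j$, the elements $t_1^{r_j(a)}y_1^{j(a)}$, $a\in[n]$, form a basis of $A^{\Sym_{n-1}}$ over $B$.
\end{proposition}
\begin{proof}
Let $f_1,\ldots,f_n$ be a homogeneous basis of $H^{\Sym_{n-1}}$ over $\CC[u]$. Let $d\in B$ be the determinant of the matrix that expresses the given elements in this basis. Applying the transpositions $(1\,i)$ and taking determinants gives $\tau_j=d\cdot\det((1\,i)f_k)$. By Lemma \ref{lem:leading},
\[
\ve(\kappa^{-j}d)=\delta/\Delta_{\Sym_{n-1}}+O(Q).
\]
By Lemma \ref{lem:unit}, $\delta/\Delta_{\Sym_{n-1}}$ is a polynomial. By Lemma \ref{lem:classical}, so is its inverse. It is therefore a nonzero constant, and $d$ is a unit.
\end{proof}

Thus $(t_1,y_1)$ embeds $\Spec A^{\Sym_{n-1}}$ in the plane over $B$ as a flat family of subschemes of length $n$. We define
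\[
\Phi:\Spec B\to\Hilb
\]
to be the morphism classifying this family. We need the following known facts about its target.

\begin{proposition}\label{prop:hilb}\leavevmode
\begin{enumerate}
\item \cite{Fog,Bri} The variety $\Hilb$ is smooth and irreducible of dimension $2n$. The subschemes with a given support cycle having $r$ distinct points form an irreducible variety of dimension $n-r$. Consequently \cite[\S4]{Nak}, the irreducible components of the locus of subschemes supported on the line $t=0$ are the $L^\lambda$, and each has dimension $n$.
\item \cite[\S3]{Hai} Let $v=y+ct$ with $c\in\CC$. The open set $U^v$ on which $v$ generates $\cO_\xi$ is the affine space of ideals $(\chi(v),\,t-g(v))$, with $\chi$ monic of degree $n$ and $g=\sum_{k<n}g_kv^k$. Its preimage in $\XX_n$ is $\Spec\CC[v_1,\ldots,v_n,g_0,\ldots,g_{n-1}]$, where the $v_i$ are the roots of $\chi$ and $t_i=g(v_i)$.
\item \cite[\S3]{Hai} The morphism $\XX_n\to\Hilb$ is finite and flat of degree $n!$.
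\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:disc}
Let $(b_k)$ be a basis of $\cP$ over an open subset of $U_j$. Then $\det(\sigma b_k)_{\sigma\in\Sym_n,\,k}^{\,2}$ is a unit times $\tau_j^{\,n!}$.
\end{lemma}
\begin{proof}
Both expressions are regular functions on a smooth variety, so it suffices to compare them outside a closed subset of codimension two. The sets $U^v$ cover all subschemes with at least $n-1$ distinct points, and the remaining subschemes have codimension at least two by Proposition \ref{prop:hilb}(1).

Over $U^v\cap U_j$, the function $\tau_j$ is a unit times $\prod_{i<k}(v_k-v_i)$. As a basis of $\cP$ there, take a homogeneous basis of $\CC[v_1,\ldots,v_n]$ over the symmetric polynomials. Its determinant is a nonzero constant times $\prod_{i<k}(v_k-v_i)^{n!/2}$, by the divisibility and degree count used in Lemma \ref{lem:classical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
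We first prove (2). The image of $\Phi$ lies in $U_j$ by Proposition \ref{prop:planar}. For polynomials $g_1,\ldots,g_n$ in $t,y$, the function $\det(g_a(t_i,y_i))/\tau_j$ on $U_j$ is the determinant of the matrix expressing the $g_a$ in the monomial basis. Its pullback to $B$, multiplied by $\tau_j\in A$, is therefore $\det(g_a(t_i,y_i))\in A$. This applies to $\tau_{j'}$, and also to $\dot\tau_j$, which is a sum of such determinants. Now (2) follows from Lemmas \ref{lem:levels}, \ref{lem:leading} and \ref{lem:unit}.

Next we prove (1). Regard $\ve_w$ as a point of $\Spec A$ with values in a field. The $n$ homomorphisms $f\mapsto\ve_w((1\,i)f)$ on $A^{\Sym_{n-1}}$ agree on $B$, and they are distinct because they send $t_1$ to $t_i$. So the subscheme classified by $\Phi$ at this point consists of the $n$ points $(t_i,\ve_w(y_i))$. Since the $\ve_w$ are jointly injective, the morphism
\[
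\big(\Phi,(t_i,y_i)_{i\in[n]}\big):\Spec A\to\Hilb\times(\CC^2)^n
\]
factors through $\XX_n$. We obtain an equivariant $B$-algebra homomorphism $\psi:\Phi^*\cP\to A$. By Proposition \ref{prop:hilb}(3) and Lemma \ref{lem:classical}, both sides are locally free of rank $n!$.

Let $(f_k)$ be a homogeneous basis of $H$ over $\CC[u]$, fix a level function $j$, and consider
\[
\rho:=\tau_j^{\,n!}\big/\det(\sigma f_k)^2
\]
in the fraction field of $B$. By Lemma \ref{lem:disc}, locally on $\Spec B$ the element $\rho$ is a unit times $(\det\psi)^2$. In particular $\rho\in B$. By Lemmas \ref{lem:classical} and \ref{lem:leading}, $\ve(\kappa^{-n!\,j}\rho)$ is a nonzero constant plus $O(Q)$. So $\rho$ is a unit by Lemma \ref{lem:unit}, and $\psi$ is an isomorphism.

Finally, (3) is an identity between forms in $du_a$ and $d\log\kappa_a$, with series differentiated termwise. We may check it after the change of variables $\ve$. In $\sum_idt_i\wedge d\log\ve(y_i)$, the two factors belonging to an edge $a<b$ contribute $(dt_a-dt_b)\wedge d\log(t_b-t_a)=0$. By Proposition \ref{prop:seidel} and the symmetry of second derivatives, both sides of (3) equal
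\[
\sum_idt_i\wedge d\log\kappa_i+\sum_{i,a}\frac{\partial(\theta_aW)}{\partial t_i}\,dt_i\wedge d\log\kappa_a.\qedhere
\]
\end{proof}

For each $a$, fix a pair $j_a,j_a'$ as in Lemma \ref{lem:levels}. Let $\hat\kappa_a$ and $\hat u_a$ denote the two elements of $B$ displayed in Theorem \ref{thm:main}(2).

\begin{remark}\label{rem:unique}
Put $\hat Q_a=\hat\kappa_{a+1}/\hat\kappa_a$. Then $B_0=\CC[\hat u][[\hat Q]]$, so $(\hat u,\hat\kappa)$ is another system of coordinates on $\Spec B$. In these coordinates $\Phi$ can be found without Gromov--Witten theory. Substitute $y_a=\hat\kappa_a\eta_a$ in the equations
\[
\tau_{j_a'}(t,y)=\hat\kappa_a\,\tau_{j_a}(t,y)\qquad(a\in[n]).
\]
By the proof of Lemma \ref{lem:leading}, the $a$th equation says, modulo $\hat Q$, that $\eta_a$ is a given ratio of products of Vandermonde determinants. By Hensel's lemma there is a unique solution in units $\eta_a$ of $\CC(t)[[\hat Q]]$. This solution determines $\hat u_a=t_a+O(\hat Q)$. Inverting these series expresses the points $(t_i,y_i)$, and hence $\Phi$, in terms of $(\hat u,\hat\kappa)$.
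\end{remark}

We now pass to the nonequivariant limit.

\begin{proof}[Proof of Theorem \ref{thm:ss}]
We have $QH(Y)=A/(t_1,\ldots,t_n)\otimes_\Lambda K$. Its points are the $\Lambda$-algebra homomorphisms $\varphi:A\to K$ with $\varphi(t_i)=0$ for all $i$. Fix such a $\varphi$. It defines a $K$-point $\tilde\xi$ of the closed subscheme
\[
N:=\{t_1=\cdots=t_n=0\}\subseteq\XX_n,
\]
lying over a $K$-point $\xi$ of $\Hilb$.

The derivations $\theta_a$ of $\Lambda$ extend uniquely to $K$. Let $\cD$ be the $K$-vector space of $\CC$-linear derivations $D:A\to K$ at $\varphi$ that kill every $t_i$ and whose restriction to $\Lambda$ is a $K$-linear combination of the $\theta_a$. It contains the $n$ derivations $\theta_a\circ\varphi$. The elements of $\cD$ vanishing on $\Lambda$ form the Zariski tangent space $\Theta$ of $\Spec QH(Y)$ at $\varphi$. Thus
\begin{equation}\label{eq:dim}
\dim\cD=n+\dim\Theta.
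\end{equation}

\emph{Step 1. If $D\in\cD$ kills all the $\hat u_a$ and $\hat\kappa_a$, then it kills $B$.}
Let $J\subseteq B_0$ be the ideal generated by the elementary symmetric polynomials $e_k(t)$. Modulo $Q$ we have $e_k(t)=e_k(u)$. So $B_0/J^2$ is $Q$-adically complete with finite-dimensional reduction, and therefore
\begin{equation}\label{eq:approx}
B_0=\CC[[Q]][u]+J^2.
\end{equation}
Let $\theta_a$ act on $B$ with the $u_b$ held fixed. We claim that, for $f\in B$,
\[
D(f)=\sum_a\varphi\Big(\frac{\partial f}{\partial u_a}\Big)D(u_a)+\sum_a\varphi(\theta_af)\,\frac{D(\kappa_a)}{\kappa_a}.
\]
Both sides are derivations at $\varphi$, so they vanish on $J^2$. They also agree on $\Lambda[u]$, and the claim follows from \eqref{eq:approx}. By Theorem \ref{thm:main}(2), the Jacobian matrix of $(\hat u,\log\hat\kappa)$ with respect to $(u,\log\kappa)$ is the identity plus $O(Q)$, so it is invertible over $B_0$. Hence $D(u_a)=D(\kappa_a)=0$ for all $a$, and $D$ kills $B$.

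\emph{Step 2. The point $\xi$ lies over the generic point of some $L^\lambda$.}
Let $\CC(\xi)\subseteq K$ be the residue field of $\Hilb$ at the image of $\xi$. It contains $\varphi(\hat u_a)$ and $\varphi(\hat\kappa_a)$. A nontrivial combination of the $\theta_a\circ\varphi$ does not kill all the $\kappa_a$. So, by Step 1, the restrictions of $\theta_1,\ldots,\theta_n$ to $\CC(\xi)$ are linearly independent over $K$. Therefore $\CC(\xi)$ has transcendence degree at least $n$ over $\CC$. Since $\xi$ is supported on the line $t=0$, the assertion follows from Proposition \ref{prop:hilb}(1).

\emph{Step 3. The tangent space of $N$ at $\tilde\xi$ has dimension $n$.}
By Step 2, the subscheme $\xi$ has distinct support points of multiplicities $\lambda_1,\lambda_2,\ldots$, and each of its local rings is generated by $t$. Indeed, these conditions define a nonempty open subset of the irreducible variety $L^\lambda$. For all but finitely many $c\in\CC$, the function $v=y+ct$ then generates $\cO_\xi$. In the $2n$ coordinates of Proposition \ref{prop:hilb}(2), the scheme $N$ is cut out by the $n$ functions $g(v_i)$, with differentials
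\[
g'(v_i)\,dv_i+\sum_{k<n}v_i^k\,dg_k\qquad(i\in[n]).
\]
If $v_i$ is a multiple root of $\chi$, then $g'(v_i)\neq0$, because $t$ generates the corresponding local ring. So a linear relation among these differentials can involve only simple roots. These roots are distinct, so their Vandermonde vectors are independent, and there is no nontrivial relation.

\emph{Step 4. Conclusion.}
By Theorem \ref{thm:main}(1), the $B$-algebra $A$ is generated by the $t_i$ and $y_i$. Together with Step 1, this shows that the natural map from $\cD$ to the tangent space of $N$ at $\tilde\xi$ is injective. By Step 3 and \eqref{eq:dim}, we get $\Theta=0$. As $\varphi$ was arbitrary, $QH(Y)$ is reduced, which proves (1).

The primitive idempotents correspond to the homomorphisms $\varphi$. By the same generation statement, $\sigma$ fixes $\varphi$ exactly when $\varphi(y_{\sigma(i)})=\varphi(y_i)$ for all $i$. Since $\sum_i[(0,\varphi(y_i))]$ is the support cycle of $\xi$, the stabilizer is a Young subgroup of type $\lambda$. Two homomorphisms $\varphi$ lie in the same orbit exactly when they agree on $B=A^{\Sym_n}$. By \eqref{eq:approx}, this happens exactly when they agree on $u_1,\ldots,u_n$. This proves (2).

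Every $\Lambda$-algebra homomorphism $\beta:B\to K$ extends to $A$, and its extensions kill the $t_i$ exactly when $\Phi(\beta)$ is supported on the line $t=0$. By Step 2, $\Phi(\beta)$ then lies on only one $L^\lambda$. This gives the bijection in (3). An orbit of type $\lambda$ spans a module with Frobenius characteristic $h_\lambda$, so by \cite{BC,GP} the number of such orbits is $c_\lambda(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
By \cite{ANR}, the number of points is the Hall scalar product $\langle p_\mu,\sum_\lambda c_\lambda(q)h_\lambda\rangle$. At $q=1$ this is the trace of a permutation of cycle type $\mu$ on $H^*(Y)$. Compute the trace in the basis of primitive idempotents.
\end{proof}

The proof of Theorem \ref{thm:ss} also shows that $QH(Y)$ is generated over $K$ by the $2n$ elements $u_a$ and $y_i$. We end with two questions that our method leaves open.

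\begin{problem}
Find a geometric statistic on the points of Theorem \ref{thm:ss}(3) whose generating polynomial is $c_\lambda(q)$.
\end{problem}

\begin{problem}
Haiman \cite{Hai93} conjectured that the monomial characters of the Hecke algebra are nonnegative on all Kazhdan--Lusztig basis elements. Is there an analogue of Theorem \ref{thm:main} for the intersection cohomology of singular Lusztig varieties that would imply this at $q=1$?
\end{problem}

\section{Appendix. Eigenvalues of Seidel elements}
Here we prove Proposition \ref{prop:seidel}. We use the shift operators of Braverman, Maulik, Okounkov and Pandharipande (see \cite{BMO}), in the form given by Iritani \cite{Iri}. Put $\pi_a=-(u_1+\cdots+u_a)=c_1^\TT(\det V_a^*)$. In this section we write $\star$ for the quantum product and $\cup$ for the classical one.

Let $k$ be a cocharacter of $\TT$, and let $\gamma$ be the automorphism $t\mapsto t-zk$ of $\CC(t,z)$. The next statement is \cite[Prop.~2.2, Rem.~3.10, Def.~3.13, Thm.~3.14]{Iri} at bulk parameter zero, combined with the divisor equation. The class $s$ is the value of the shift operator on $1$.

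\begin{proposition}\label{prop:shift}
Let $Z$ be a connected component of $Y$, and let $w_{\min}\in Z$ be a fixed point all of whose tangent weights $\alpha$ satisfy $\alpha(k)\geq0$. There are a $\CC(t,z)[[Q]]$-linear automorphism $M=1+O(Q)$ of $(H_\TT^*(Z)\otimes_{\CC[t]}\CC(t,z))[[Q]]$ and a class $s\in H_\TT^*(Z)[z][[Q]]$ such that
\begin{align}
zQ_a\frac{\partial M}{\partial Q_a}&=M\circ(\pi_a\star)-(\pi_a\cup)\circ M\qquad(a<n),\label{eq:qde}\\
(Ms)|_w&=F_w\cdot\gamma\big((M1)|_w\big)\qquad(w\in Z^\TT).\label{eq:shift}
\end{align}
Here, with $\alpha$ running over the tangent weights at $w$,
\[
F_w=\prod_{a<n}Q_a^{\,\pi_a|_{w_{\min}}(k)-\pi_a|_w(k)}\ \prod_\alpha\frac{\prod_{c\leq0}(\alpha+cz)}{\prod_{c\leq-\alpha(k)}(\alpha+cz)}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:seidel}]
Fix $i$, and take $k$ with $t_i(k)=-1$ and $t_l(k)=0$ for $l\neq i$. On each component $Z$, put $a_0=w_{\min}^{-1}(i)$ and define
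\[
y_i:=\kappa_{a_0}\,s|_{z=0}.
\]
This defines $y_i\in A$. Let $w\in Z$ be a fixed point and $a=w^{-1}(i)$. Then $\pi_c|_w(k)$ is $1$ for $c\geq a$ and $0$ otherwise, so the monomial in $F_w$ is $\kappa_a/\kappa_{a_0}$. At $z=0$ the remaining factor is $\prod_\alpha\alpha^{\alpha(k)}$. Thus
\begin{equation}\label{eq:F}
\kappa_{a_0}F_w|_{z=0}=\kappa_a\,\frac{\prod_{b>a,\ \{a,b\}\in E}(t_{w(b)}-t_i)}{\prod_{b<a,\ \{b,a\}\in E}(t_i-t_{w(b)})}.
\end{equation}

Use the restrictions to fixed points as coordinates, and let $P_c$ be the matrix of $\pi_c\star$. Write the row of $M$ indexed by $w$ as $m_wr$, where $m_w=1+O(Q)$ is the diagonal entry and $r$ is a row vector with $r_w=1$. Equation \eqref{eq:qde} becomes
\begin{equation}\label{eq:row}
zQ_c\frac{\partial\log m_w}{\partial Q_c}=(rP_c)_w-\pi_c|_w,\qquad zQ_c\frac{\partial r}{\partial Q_c}=rP_c-(rP_c)_w\,r.
\end{equation}
Let $r_{d,w'}$ be the coefficient of $Q^d$ in the entry of $r$ indexed by $w'\neq w$. The second equation expresses
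\[
\big(zd_c+\pi_c|_w-\pi_c|_{w'}\big)\,r_{d,w'}
\]
as a polynomial over $\CC(t)$ in the coefficients of $r$ of lower order. There is some $c$ with $\pi_c|_w\neq\pi_c|_{w'}$. By induction, all coefficients of $r$ are regular at $z=0$. By the first equation, so are those of $z\log m_w$. Put $r^0=r|_{z=0}$ and $W_w=(z\log m_w)|_{z=0}$.

Setting $z=0$ in \eqref{eq:row} shows that $r^0$ is a common left eigenvector of the $P_c$, with eigenvalues $\pi_c|_w+Q_c\,\partial W_w/\partial Q_c$. The functionals $\ve_{w'}$ form a basis of common left eigenvectors, and their systems of eigenvalues are already distinct modulo $Q$. Hence $r^0$ is a multiple of $\ve_w$, and
\begin{equation}\label{eq:eigen}
\ve_w(f)=\frac{r^0(f)}{r^0(1)},\qquad\ve_w(\pi_c)=\pi_c|_w+Q_c\frac{\partial W_w}{\partial Q_c}.
\end{equation}

Equation \eqref{eq:shift} reads $r(s)=F_w\cdot(\gamma(m_w)/m_w)\cdot\gamma(r(1))$. Since $\gamma$ replaces $t_i$ by $t_i+z$ and $z\log m_w$ is regular at $z=0$, the value of $\gamma(m_w)/m_w$ at $z=0$ is $\exp(\partial W_w/\partial t_i)$. Therefore
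\begin{equation}\label{eq:y}
\ve_w(y_i)=\kappa_{a_0}F_w|_{z=0}\cdot\exp\Big(\frac{\partial W_w}{\partial t_i}\Big).
\end{equation}
Take $w=e$ and $W=W_e$. The formula for $\ve(y_i)$ follows from \eqref{eq:F} and \eqref{eq:y}. The formula for $\ve(u_a)$ follows from \eqref{eq:eigen}, because $u_a=\pi_{a-1}-\pi_a$, with $\pi_0=0$ and $\pi_n=-\sum_lt_l$.

It remains to prove equivariance. By \eqref{eq:eigen}, the series $W_w=O(Q)$ is determined by the $\ve_w(\pi_c)$. The classes $\pi_c$ are invariant, so $W_{\sigma w}=\sigma(W_w)$. Now \eqref{eq:F} and \eqref{eq:y} give
\[
\ve_{\sigma w}(y_{\sigma(i)})=\sigma(\ve_w(y_i))=\ve_{\sigma w}(\sigma y_i)
\]
for all $w$. Since the $\ve_w$ are jointly injective, $\sigma y_i=y_{\sigma(i)}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ANR} A. Abreu, A. Nigro and S. Ram, \emph{Counting points on Hessenberg varieties over finite fields}, arXiv:2411.05096.
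\bibitem{Bat} V. Batyrev, \emph{Quantum cohomology rings of toric manifolds}, Ast\'erisque 218 (1993).
\bibitem{BBP} V. Benedetti, S. Billi and N. Perrin, \emph{Monodromy and big quantum cohomology of hyperplane sections of (co)adjoint varieties}, arXiv:2610.26037.
\bibitem{BP} V. Benedetti and N. Perrin, \emph{Cohomology of hyperplane sections of (co)adjoint varieties}, arXiv:2207.02089.
\bibitem{BMO} A. Braverman, D. Maulik and A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).
\bibitem{Bri} J. Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\,\CC\{x,y\}$}, Invent. Math. 41 (1977).
\bibitem{BC} P. Brosnan and T. Chow, \emph{Unit interval orders and the dot action on the cohomology of regular semisimple Hessenberg varieties}, Adv. Math. 329 (2018).
\bibitem{ChP} P.-E. Chaput and N. Perrin, \emph{On the quantum cohomology of adjoint varieties}, arXiv:0904.4824.
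\bibitem{CHL} S. Cho, J. Hong and E. Lee, \emph{Bases of the equivariant cohomologies of regular semisimple Hessenberg varieties}, arXiv:2008.12500.
\bibitem{CP} S. Cho and S. Park, \emph{Permutation module decomposition of the cohomology of Hessenberg varieties associated with lollipop graphs}, arXiv:2607.03284.
\bibitem{DPS} F. De Mari, C. Procesi and M. Shayman, \emph{Hessenberg varieties}, Trans. Amer. Math. Soc. 332 (1992).
\bibitem{Fog} J. Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. 90 (1968).
\bibitem{GK} A. Givental and B. Kim, \emph{Quantum cohomology of flag manifolds and Toda lattices}, Comm. Math. Phys. 168 (1995).
\bibitem{GMRWW} S. Griffin, A. Mellit, M. Romero, K. Weigl and J. Wen, \emph{On Macdonald expansions of $q$-chromatic symmetric functions and the Stanley--Stembridge conjecture}, arXiv:2504.06936.
\bibitem{Gro} I. Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. 3 (1996).
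\bibitem{GP} M. Guay-Paquet, \emph{A second proof of the Shareshian--Wachs conjecture, by way of a new Hopf algebra}, arXiv:1601.05498.
\bibitem{Hai93} M. Haiman, \emph{Hecke algebra characters and immanant conjectures}, J. Amer. Math. Soc. 6 (1993).
\bibitem{Hai} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).
\bibitem{HPT} M. Harada, M. Precup and J. Tymoczko, \emph{Toward permutation bases in the equivariant cohomology rings of regular semisimple Hessenberg varieties}, arXiv:2101.03191.
\bibitem{Hik} T. Hikita, \emph{A proof of the Stanley--Stembridge conjecture}, arXiv:2410.12758.
\bibitem{Iri} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017); arXiv:1411.6840.
\bibitem{Kos} B. Kostant, \emph{Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$}, Selecta Math. 2 (1996).
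\bibitem{MT} D. McDuff and S. Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006).
\bibitem{Nak} H. Nakajima, \emph{Jack polynomials and Hilbert schemes of points on surfaces}, arXiv:alg-geom/9610021.
\bibitem{OAI} OpenAI, \emph{Elementary positivity of chromatic quasisymmetric functions}, preprint (2026), \url{https://github.com/openai/math}.
\bibitem{Sei} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem{SW} J. Shareshian and M. Wachs, \emph{Chromatic quasisymmetric functions}, Adv. Math. 295 (2016).
\bibitem{Tel} C. Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the ICM, Seoul, 2014.
\bibitem{Tym} J. Tymoczko, \emph{Permutation actions on equivariant cohomology of flag varieties}, Toric Topology, Contemp. Math. 460 (2008).
\end{thebibliography}
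\end{document}
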